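\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Lk}{Lk}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Abar}{\overline{A}}

\title{The strong Lefschetz property of manifolds\\ in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

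\begin{abstract}
We prove the algebraic form of Kalai's manifold $g$-conjecture in characteristic zero for all triangulated orientable manifolds, with no restriction on the torsion in their homology. More generally, the strong Lefschetz property holds for every oriented $(d-1)$-dimensional pseudomanifold with at most $d+1$ singular vertices. For any number of isolated singularities, only the middle map can fail. A six-dimensional example shows that both statements are sharp. As applications we obtain the $g$-theorem for rational homology spheres with a sparse singular set, and we remove the hypothesis on the torsion of the manifold from a theorem of Larson, Novik, and Stapledon on Hodge--Riemann determinants. Our main tool is an anisotropy theorem, proved by reducing modulo $2$ in the dual of the usual lattice.
\end{abstract}

\section{Introduction}

The subject of this paper is the Lefschetz property of face rings over fields of characteristic zero. This is the setting of the classical $g$-theorem. For manifolds it is now less well understood than characteristic two.

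Stanley \cite{St80} derived the necessity part of the $g$-theorem from the hard Lefschetz theorem. Kalai conjectured a counterpart for every connected, orientable manifold: a specific quotient of a generic Artinian reduction of the face ring should be Gorenstein and have the strong Lefschetz property, see \cite[Section 7]{Nov98}. Novik and Swartz \cite{NS09} proved the Gorenstein part. They also showed that the enumerative consequences of the conjecture follow from the case of spheres. In characteristic two the Lefschetz part follows from the anisotropy method of Papadakis and Petrotou \cite{PP}, as developed in \cite{APP, KX}.

Lefschetz theorems for manifolds and pseudomanifolds in characteristic zero were announced in \cite{Adi, APP}. However, Adiprasito and Hakavuori \cite[Appendix B]{AH} recently constructed a rational homology $6$-sphere that contains the complete $3$-skeleton on nine vertices, and such a sphere has no Lefschetz element. Thus the statement is false for rational homology manifolds, and any proof has to use more than rational information about the links. The known way of doing this is to reduce modulo $2$. It was carried out by Karu and Xiao \cite{KX} for $\F_2$-homology spheres, and by Larson, Novik, and Stapledon \cite{LNS} for manifolds such that neither the manifold nor any link has $2$-torsion in its integral homology. To our knowledge these are the strongest results in characteristic zero with complete proofs. They do not cover, for instance, the odd-dimensional real projective spaces of dimension at least three.

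The obstacle is that $2$-torsion makes the Gorenstein quotient smaller in characteristic two than in characteristic zero, so that a non-zero class can vanish on reduction. Our main idea is to normalize a class by its pairings with monomials rather than by its coefficients. A class normalized in this way need not be integral. It is, however, integral on the star of every nonsingular face, and this is enough to run the characteristic two argument on the terms that matter.

Section 2 collects the background. In Section 3 we prove the anisotropy theorem, Theorem \ref{thm:aniso}. Section 4 derives the strong Lefschetz property for pseudomanifolds with few or low-dimensional singularities, Theorem \ref{thm:SLP}, and hence Kalai's conjecture in characteristic zero, Corollary \ref{cor:Kalai}. Sections 5 and 6 contain the applications to $g$-vectors of rational homology spheres and to Hodge--Riemann determinants, Theorems \ref{thm:g} and \ref{thm:det}. In Section 7 we show that Theorem \ref{thm:SLP} is sharp in dimension six and state two problems. One of them is the numerical $g$-conjecture for \emph{all} rational homology spheres, which we do not settle.

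\section{Preliminaries}

We fix notation and recall the one result from characteristic two on which the proofs rest. For undefined terminology see \cite{St96}.

\subsection{Pseudomanifolds and their singular faces}

Throughout, $\Delta$ is a $(d-1)$-dimensional simplicial complex on the vertex set $V$, and $d\ge 2$. We say that $\Delta$ is a \emph{pseudomanifold} if it is pure, every face with $d-1$ vertices lies in exactly two facets, and any two facets are connected by a sequence of facets in which neighbors share $d-1$ vertices. It is \emph{oriented} if its facets carry compatible orientations.

A complex is a \emph{homology sphere} over a field if the link of each face, the empty face included, has the homology of a sphere of the appropriate dimension over that field. A face of $\Delta$ is \emph{nonsingular} if its link is an $\F_2$-homology sphere, and \emph{singular} otherwise. The singular faces form a subcomplex.

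We say that $\Delta$ is a \emph{closed $\F_2$-homology manifold} if it has no singular vertices. Every triangulation of a closed topological manifold, PL or not, is of this kind. By the universal coefficient theorem, such a complex is also a rational homology manifold. We say that $\Delta$ has \emph{isolated singularities} if it has no singular edges.

\subsection{Artinian reductions and the degree map}

Let $a_{tv}$ and $c_{tv}$, for $1\le t\le d$ and $v\in V$, be independent indeterminates, and put
\[
\theta_t=\sum_{v\in V}a_{tv}x_v,\qquad \ell_t=\sum_{v\in V}c_{tv}x_v,\qquad \ell=\ell_1 .
\]
Let $\OO$ be the localization of $\Z[a,c]$ at the prime ideal $(2)$. It is a discrete valuation ring with fraction field $K=\Q(a,c)$ and residue field $\kappa=\F_2(a,c)$. The partial derivatives with respect to the $c_{tv}$ preserve both $\OO$ and $2\OO$.

For $R\in\{K,\OO,\kappa\}$ let $R[\Delta]$ be the Stanley--Reisner ring, and set
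\[
A_R=R[\Delta]/(\theta_1,\dots,\theta_d).
\]
Superscripts denote graded components. We write $x_F=\prod_{v\in F}x_v$. If $|F|=d$, then $[F]$ denotes the minor of $(a_{tv})$ on the columns of $F$. It is a unit of $\OO$.

\begin{lemma}\label{lem:straighten}
Let $G\in\Delta$ and $g\in A_\OO^j$. Then $x_Gg$ is an $\OO$-linear combination of monomials $x_F$ with $G\subseteq F\in\Delta$ and $|F|=|G|+j$.
\end{lemma}

\begin{proof}
Consider a monomial that is divisible by $x_v^2$ and whose support lies in a facet $\Phi$. As $[\Phi]$ is a unit, $x_v$ is an $\OO$-linear combination in $A_\OO$ of the $x_w$ with $w\notin\Phi$. Substituting this for one factor $x_v$ gives monomials with strictly larger support. Repeat until all monomials are squarefree or zero.
\end{proof}

From now on $\Delta$ is an oriented pseudomanifold. There is an isomorphism $\Vol:A_K^d\to K$, the \emph{degree map}, with $\Vol(x_\Phi)=\pm1/[\Phi]$ for every facet $\Phi$, the sign being given by the orientation; see \cite[Section 2]{LNS}. By Lemma \ref{lem:straighten}, $\Vol$ maps $A_\OO^d$ to $\OO$. Its reduction modulo $2$ is the degree map of $A_\kappa$, which we also denote by $\Vol$.

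For $R=K$ or $\kappa$, the \emph{Gorenstein quotient} $\Abar_R$ is the quotient of $A_R$ by the ideal generated by all homogeneous $y$ such that $\Vol(yz)=0$ for every $z$ of complementary degree. We abbreviate $\Abar_K$ to $\Abar$. The pairing $\Abar_R^i\times\Abar_R^{d-i}\to R$ is perfect. Hence an element of degree $i$ that is killed by all monomials of some degree $j\le d-i$ is zero.

Novik and Swartz identified this ring for manifolds.

\begin{theorem}[\cite{NS09}]\label{thm:NS}
Let $\Delta$ be a connected, orientable homology manifold without boundary over an infinite field, and take any linear system of parameters. The Gorenstein quotient is obtained from the Artinian reduction by factoring out the socle in degrees below $d$. For $0\le i<d$, its $i$-th component has dimension
\[
h''_i(\Delta)=h_i(\Delta)-\binom{d}{i}\sum_{j=1}^{i}(-1)^{i-j}\tilde\beta_{j-1}(\Delta).
\]
\end{theorem}

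We say that $\Delta$ has the \emph{strong Lefschetz property in characteristic zero} if
\[
\cdot\,\ell^{d-2i}:\Abar^i\to\Abar^{d-i}
\]
is an isomorphism for all $i\le d/2$. This is a statement about ranks of matrices over $\Q(a,c)$. It therefore implies the same property for generic linear forms over any field of characteristic zero. The quadratic form $u\mapsto\Vol(\ell^{d-2i}u^2)$ on $\Abar^i$ is the \emph{Hodge--Riemann form}. It is \emph{anisotropic} if it vanishes only at $u=0$.

\subsection{Anisotropy in characteristic two}

For a sequence $I=(v_1,\dots,v_d)$ of vertices, put $x_I=x_{v_1}\cdots x_{v_d}$ and $\partial_I=\partial/\partial a_{1v_1}\cdots\partial/\partial a_{dv_d}$. The square root of a monomial is understood to be $0$ unless all its exponents are even. Karu and Xiao \cite[Theorem 4.1]{KX} proved that in characteristic two, for every pseudomanifold and every monomial $m$ of degree $d$,
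\begin{equation}\label{eq:KX}
\partial_I\Vol(m)=\Vol\big(\sqrt{x_I\,m}\big)^2 .
\end{equation}
The following consequence is the anisotropy theorem of \cite{PP, APP, KX}. We derive it in the form that we need.

\begin{lemma}\label{lem:char2}
Let $G\in\Delta$, let $h\in A_\kappa^i$, and assume that $e=d-|G|-2i\ge0$. If $\Vol(x_G\ell^eh^2)=0$, then $x_Gh=0$ in $\Abar_\kappa$.
\end{lemma}

\begin{proof}
Let $y=\sum_\mu\lambda_\mu\mu$ be a combination of monomials of degree $q$, so that $y^2=\sum_\mu\lambda_\mu^2\mu^2$. Let $n$ be a monomial divisible by $x_G$. We make two observations.

(a) \emph{If $\deg n=d-2q$ and $\Vol(ny^2)=0$, then $ny=0$ in $\Abar_\kappa$.} Given a monomial $m$ of degree $q$, choose $I$ with $x_I=nm^2$. Derivatives commute with multiplication by squares, so \eqref{eq:KX} gives
\[
0=\partial_I\Vol(ny^2)=\sum_\mu\lambda_\mu^2\Vol(nm\mu)^2=\Vol(nmy)^2 .
\]

(b) \emph{If $\deg n=d-2q-1$ and $\Vol(n\ell y^2)=0$, then $ny=0$ in $\Abar_\kappa$.} Differentiating with respect to $c_{1v}$ gives $\Vol(nx_vy^2)=0$. By (a), $nx_vy=0$ for every $v$, and so $ny=0$.

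These observations prove the lemma for $e\le1$. For $e\ge2$, induction on $e$ applied to $\ell h$ shows that $x_G\ell h=0$ in $\Abar_\kappa$. Hence $\Vol(x_Gm\ell h^2)=0$ for every monomial $m$ of degree $e-1$. By (b), all these monomials kill $x_Gh$, and so $x_Gh=0$.
\end{proof}

\section{Anisotropy in characteristic zero}

The main result of this section is stated relative to a face $B$. We will use it when $B$ is empty or a vertex.

\begin{theorem}\label{thm:aniso}
Let $\Delta$ be an oriented pseudomanifold and let $B\in\Delta$. Let $s\ge|B|$ be an integer such that every face that contains $B$ and has at least $s$ vertices is nonsingular. Let $u\in\Abar^i$ satisfy $x_Bu\neq0$, and assume that $e=d-|B|-2i\geq 0$.
\begin{enumerate}
\item If $|B|+e\ge s$, then $\Vol(x_B\ell_1\ell_2\cdots\ell_e\,u^2)\ne0$.
\item If $|B|+\lceil e/2\rceil\ge s$, then $\Vol(x_B\ell^eu^2)\neq0$.
\end{enumerate}
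\end{theorem}

We prepare the proof with a definition and two lemmas. The face $B$ is fixed in all three. Elements of $A_\OO$ are identified with their images in $\Abar$.

\begin{definition}
A class $y\in\Abar^q$ is \emph{bounded} if $\Vol(x_Byz)\in\OO$ for all $z\in A_\OO^{d-|B|-q}$. It is \emph{primitive} if, in addition, one of these values is a unit.
\end{definition}

It suffices to test these conditions on monomials $z$. If $x_By\ne0$, then $2^ty$ is primitive for some $t\in\Z$. A bounded class need not lie in $A_\OO$, but it agrees with an element of $A_\OO$ on each nonsingular star.

\begin{lemma}\label{lem:local}
Let $y\in\Abar^q$ be bounded, and let $F\supseteq B$ be a nonsingular face. Then $x_Fy=x_Fh$ in $\Abar$ for some $h\in A_\OO^q$.
\end{lemma}

\begin{proof}
We may assume that $q\le d-|F|$, since otherwise $x_Fy=0$. Multiplication by $x_F$ kills every monomial that is not supported on the star of $F$. Hence $(y',z)\mapsto\Vol(x_Fy'z)$ is a pairing on $S=\OO[\st F]/(\theta_1,\dots,\theta_d)$.

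As $\lk F$ is an $\F_2$-homology sphere, $S/2S$ is a Gorenstein algebra with socle in degree $d-|F|$ \cite[Chapter II.5]{St96}. For a facet $\Phi\supseteq F$, the value $\Vol(x_Fx_{\Phi\setminus F})$ is a unit. The pairing is therefore perfect modulo $2$.

Choose $y_1,\dots,y_p\in A_\OO^q$ and $z_1,\dots,z_p\in A_\OO^{d-|F|-q}$ that map to bases of the corresponding components of $S/2S$. The matrix $\big(\Vol(x_Fy_jz_k)\big)$ is invertible over $\OO$. Since $y$ is bounded and $B\subseteq F$, the values $\Vol(x_Fyz_k)$ lie in $\OO$. So there is an $\OO$-linear combination $h$ of the $y_j$ with $\Vol(x_F(y-h)z_k)=0$ for all $k$. By Nakayama's lemma the $z_k$ generate $S^{d-|F|-q}$. Thus $x_F(y-h)=0$ in $\Abar$.
\end{proof}

\begin{lemma}\label{lem:unit}
Let $w\in\Abar^q$ be primitive, and assume that $f=d-|B|-2q\ge0$. Let $\G$ be a family of faces that contain $B$ and have $|B|+f$ vertices. Suppose that
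\begin{itemize}
\item the monomials $x_G$, $G\in\G$, span $x_BA_\OO^f$ over $\OO$, and
\item for each $G\in\G$ there is $h_G\in A_\OO^q$ with $x_Gw=x_Gh_G$ in $\Abar$.
\end{itemize}
Then $\Vol(x_B\ell_1\cdots\ell_f\,w^2)$ is a unit of $\OO$.
\end{lemma}

\begin{proof}
For a sequence $J=(v_1,\dots,v_f)$ of vertices put $b_J=\Vol(x_Bx_Jw^2)$. By the two hypotheses, $x_Bx_Jw=x_Bh$ for some $h\in A_\OO$. Consequently
\begin{equation}\label{eq:int}
\Vol(x_Bx_J\,w\,y)\in\OO\qquad\text{for every bounded }y\in\Abar^q .
\end{equation}
In particular, $b_J\in\OO$.

Let $D$ be the derivative with respect to one of the $c_{tv}$. The ring $\Abar$ and its degree map are obtained by extension of scalars from $\Q(a)$. So $D$ acts on $\Abar$ as a derivation that kills all monomials and commutes with $\Vol$. For a monomial $z$ we have $\Vol(x_B(Dw)z)=D\Vol(x_Bwz)\in\OO$. Thus $Dw$ is bounded, and \eqref{eq:int} yields
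\[
Db_J=2\Vol(x_Bx_J\,w\,Dw)\in2\OO .
\]
In other words, the residue $\bar b_J\in\kappa$ is killed by every $\partial/\partial c_{tv}$.

Suppose that $\Vol(x_B\ell_1\cdots\ell_fw^2)$ is not a unit. Then
\[
\sum_Jc_{1v_1}\cdots c_{fv_f}\,\bar b_J=0 .
\]
Applying $\partial/\partial c_{1v_1}\cdots\partial/\partial c_{fv_f}$ shows that $\bar b_J=0$ for every $J$. Let $G\in\G$, and let $J$ list the vertices of $G\setminus B$. Then
\[
\Vol(x_Gh_G^2)=\Vol(x_Gw^2)=b_J\in2\OO .
\]
By Lemma \ref{lem:char2} with $e=0$, it follows that $\Vol(x_Gwz)=\Vol(x_Gh_Gz)\in2\OO$ for all $z\in A_\OO^q$. But the products $x_Gz$ span $x_BA_\OO^{f+q}$, and $f+q=d-|B|-q$. This contradicts the primitivity of $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:aniso}]
After scaling we may assume that $u$ is primitive.

For part 1, let $\G$ consist of all faces that contain $B$ and have $|B|+e$ vertices. They are nonsingular. By Lemmas \ref{lem:straighten} and \ref{lem:local}, the hypotheses of Lemma \ref{lem:unit} hold with $w=u$ and $f=e$.

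For part 2, write $e=f+2j$ with $f\in\{0,1\}$, so that $|B|+f+j\ge s$. Put $w=\ell^ju$. This class is bounded, and
\[
\Vol(x_B\ell^eu^2)=\Vol(x_B\ell_1^f\,w^2).
\]
Let $\G$ consist of all faces that contain $B$ and have $|B|+f$ vertices. We check the hypotheses of Lemma \ref{lem:unit}. The spanning condition is Lemma \ref{lem:straighten}.

Let $G\in\G$. By Lemma \ref{lem:straighten}, $x_G\ell^j=\sum_Fq_Fx_F$, where $q_F\in\OO$ and each $F$ is a face with $F\supseteq G$ and $|F|=|B|+f+j\ge s$. These faces are nonsingular, so Lemma \ref{lem:local} gives $x_Fu=x_Fh_F$ with $h_F\in A_\OO$. Hence
\[
x_Gw=x_G\sum_Fq_F\,x_{F\setminus G}\,h_F ,
\]
as required.

It remains to show that $w$ is primitive. By Lemma \ref{lem:straighten}, there is a face $F\supseteq B$ with $d-i$ vertices such that $\Vol(x_Fu)$ is a unit. As $|B|\le s\le d-i$, we can choose $G$ with $B\subseteq G\subseteq F$ and $|G|=s$. Write $x_Gu=x_Gh$ with $h\in A_\OO^i$, and let $\bar h$ be the image of $h$ in $A_\kappa$. Then $x_G\bar h\ne0$ in $\Abar_\kappa$. Moreover,
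\[
d-s-2i=|B|+f+2j-s\ \ge\ j .
\]
Lemma \ref{lem:char2} shows that $x_G\ell^{d-s-2i}\bar h\neq0$, and hence that $x_G\ell^j\bar h\ne0$, in $\Abar_\kappa$. So $\Vol(x_Gwz)=\Vol(x_G\ell^jhz)$ is a unit for some monomial $z$. Since $B\subseteq G$, the class $w$ is primitive.
\end{proof}

Part 1 has a variant in which the singular faces may have any dimension, as long as there are not too many singular edges. We call the singular set of $\Delta$ \emph{sparse} if the vertices can be ordered so that each vertex is joined by singular edges to at most $d-1$ later vertices.

\begin{proposition}\label{prop:sparse}
Let $\Delta$ be an oriented pseudomanifold with a sparse singular set. If $e=d-2i\ge2$ and $0\ne u\in\Abar^i$, then $\Vol(\ell_1\cdots\ell_e\,u^2)\neq0$.
\end{proposition}

\begin{proof}
Let $N\subseteq A_\OO^2$ be the span of the monomials of nonsingular edges. We show that $x_vx_w\in N$ for every singular edge $\{v,w\}$ with $v<w$, by induction on $v$.

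Let $S$ consist of $v$ and the later vertices joined to $v$ by singular edges. As $|S|\le d$ and all minors of $(a_{tv})$ are units, $x_w$ is an $\OO$-linear combination of the $x_y$ with $y\notin S$. For such a vertex $y$, the set $\{v,y\}$ is a non-face, a nonsingular edge, or a singular edge with $y<v$. In each case $x_vx_y\in N$, and so $x_vx_w\in N$.

By Lemma \ref{lem:straighten} we now have $N=A_\OO^2$. By the same lemma, $A_\OO^e=N\cdot A_\OO^{e-2}$ is spanned by monomials of faces that contain a nonsingular edge. Such faces are nonsingular. Scale $u$ to be primitive, and apply Lemmas \ref{lem:local} and \ref{lem:unit} with $B=\emptyset$ and with $\G$ the family of nonsingular faces with $e$ vertices.
\end{proof}

\section{The strong Lefschetz property}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:SLP}
Let $\Delta$ be an oriented $(d-1)$-dimensional pseudomanifold.
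\begin{enumerate}
\item If $\Delta$ has at most $d+1$ singular vertices, then $\Delta$ has the strong Lefschetz property in characteristic zero.
\item Suppose that every singular face has fewer than $s$ vertices, where $s\ge1$. Then $\cdot\,\ell^{d-2i}:\Abar^i\to\Abar^{d-i}$ is an isomorphism whenever $d-2i\ge2s-2$. In particular, if $\Delta$ has isolated singularities, then this map is an isomorphism unless $d-2i=1$.
\end{enumerate}
\end{theorem}

To pass from anisotropy at the vertices to the Lefschetz property, we differentiate with respect to $\ell$. Related first-order arguments underlie the perturbation lemma of \cite{Adi} and the Lagrangian criterion of \cite[Section 8]{AH}.

\begin{lemma}\label{lem:support}
Let $e=d-2i\ge1$, and let $u\in\Abar^i$ satisfy $\ell^eu=0$. Let $v$ be a vertex and $s\geq 1$ an integer such that every face that contains $v$ and has at least $s$ vertices is nonsingular. If $e\ge2s-2$, then $x_vu=0$. In particular, $x_vu=0$ for every nonsingular vertex $v$.
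\end{lemma}

\begin{proof}
Apply $D=\partial/\partial c_{1v}$ to the equation $\Vol(\ell^eu^2)=0$. This gives
\[
e\Vol(x_v\ell^{e-1}u^2)+2\Vol(\ell^eu\,Du)=0 .
\]
The second term vanishes, and $e\ne0$ in $K$. Hence $\Vol(x_v\ell^{e-1}u^2)=0$. The inequality $e\ge2s-2$ is equivalent to $1+\lceil(e-1)/2\rceil\ge s$, so Theorem \ref{thm:aniso}(2) applies with $B=\{v\}$.
\end{proof}

The second lemma uses the parameters to eliminate the variables that Lemma \ref{lem:support} does not reach. For a single vertex this step appears in \cite[proof of Theorem 3.1]{NS20}.

\begin{lemma}\label{lem:corank}
Let $T\subseteq V$, and suppose that the columns of $(a_{tv})$ indexed by $T$ have rank at least $|T|-1$. If $u\in\Abar^i$ satisfies $\ell^{d-2i}u=0$ and $x_vu=0$ for all $v\notin T$, then $u=0$.
\end{lemma}

\begin{proof}
Let $W$ be the span of $\theta_1,\dots,\theta_d$ and the $x_v$ with $v\notin T$. Every element of $W$ kills $u$, and $W$ has codimension at most one in the space of linear forms. If $W$ is a proper subspace, then $\ell\notin W$, because $W$ is defined over $\Q(a)$. So in either case $W$ and $\ell$ span all linear forms. It follows that every monomial of degree $d-2i$ kills $u$, and hence that $u=0$.
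\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:SLP}]
As $\Abar^i$ and $\Abar^{d-i}$ have the same dimension, it suffices to prove injectivity, and we may assume that $d-2i\ge1$. Let $\ell^{d-2i}u=0$.

In part 2, Lemma \ref{lem:support} shows that $x_vu=0$ for all $v$, and so $u=0$. In part 1, let $T$ be the set of singular vertices. Its columns have rank $\min(|T|,d)\ge|T|-1$. Thus $u=0$ by Lemmas \ref{lem:support} and \ref{lem:corank}.
\end{proof}

Combining Theorem \ref{thm:SLP}(1) with Theorem \ref{thm:aniso}(2) for $B=\emptyset$ and $s=1$, we obtain Kalai's conjecture in characteristic zero.

\begin{corollary}\label{cor:Kalai}
Let $\Delta$ be a connected, closed $\F_2$-homology manifold that is orientable over $\Q$, for instance any triangulation of a connected, closed, orientable topological manifold. Then $\Delta$ has the strong Lefschetz property in characteristic zero. Moreover, the Hodge--Riemann form on $\Abar^i$ is anisotropic for every $i<d/2$.
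\end{corollary}

\begin{remark}
Let $\Delta$ triangulate a connected, orientable manifold with boundary, and let $\hat\Delta$ be obtained by coning off the whole boundary with one new vertex. Then $\hat\Delta$ is an oriented pseudomanifold with at most one singular vertex, so it too has the strong Lefschetz property in characteristic zero. The Hilbert function of its Gorenstein quotient was computed in \cite{NS20}, where the weak Lefschetz property was deduced from that of the vertex links.
\end{remark}

\section{Applications: $g$-theorems for rational homology spheres}

Stanley asked whether the generalized lower bound inequalities hold for all Gorenstein* complexes \cite[Problem 1]{St00}. These are the rational homology spheres, and they may have many singular faces in our sense. As usual, let $g_0=1$ and $g_i=h_i-h_{i-1}$. An \emph{$M$-vector} is the Hilbert function of a standard graded algebra.

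\begin{theorem}\label{thm:g}
Let $\Delta$ be a $(d-1)$-dimensional rational homology sphere.
\begin{enumerate}
\item If the singular set of $\Delta$ is sparse, or if $\Delta$ has at most $d+1$ singular vertices, then $(g_0,g_1,\dots,g_{\lfloor d/2\rfloor})$ is an $M$-vector.
\item If every singular face has fewer than $s$ vertices, then $(g_0,g_1,\dots,g_t)$ is an $M$-vector for every $t\le\min\{d/2,\ (d-s)/2+1\}$.
\end{enumerate}
\end{theorem}

\begin{proof}
The complex $\Delta$ is an orientable pseudomanifold, and $A_K=\Abar$ has Hilbert function $h(\Delta)$. Suppose that $\cdot\,\ell:\Abar^i\to\Abar^{i+1}$ is injective for all $i<t$. Then $\Abar/\ell\Abar$ has dimensions $g_0,\dots,g_t$ in degrees $0,\dots,t$, which is the assertion.

Injectivity in degree $i<d/2$ holds as soon as $\cdot\,\ell^{d-2i}$ is injective or $\Vol(\ell_1\cdots\ell_{d-2i}u^2)\ne0$ for all $u\ne0$. In part 1 we have $d-2i\ge2$ for all $i<\lfloor d/2\rfloor$, so Proposition \ref{prop:sparse} or Theorem \ref{thm:SLP}(1) applies. In part 2 we have $d-2i\ge s$ for all $i<t$, so Theorem \ref{thm:aniso}(1) applies with $B=\emptyset$.
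\end{proof}

Together with the theorem of Billera and Lee \cite{BL}, this gives the following.

\begin{corollary}
Let $\Delta$ be a rational homology sphere. Assume that its singular set is sparse, as is the case for isolated singularities, or that $d$ is odd and the singular set has dimension at most one. Then $\Delta$ has the $f$-vector of a simplicial $d$-polytope.
\end{corollary}

\section{Applications: determinants of Hodge--Riemann forms}

Let $D_q(\Delta)\in K^\times/(K^\times)^2$ be the determinant of the bilinear form $(y,z)\mapsto\Vol(\ell^{d-2q}yz)$ on $\Abar^q$. For a $d$-subset $F$ of $V$, the polynomial $[F]$ is irreducible, so the order of vanishing $\ord_{[F]}D_q(\Delta)$ is defined modulo $2$.

The next theorem is proved in \cite{LNS} for $q=0$ and $q=d/2$, and for all $q$ when the homology of $\Delta$ has no $2$-torsion. That paper uses $\sum_vx_v$ in place of $\ell$. The two settings differ by the substitution $x_v\mapsto c_{1v}x_v$, $a_{tv}\mapsto a_{tv}/c_{1v}$, which does not affect the orders of vanishing.

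\begin{theorem}\label{thm:det}
Let $\Delta$ be as in Corollary \ref{cor:Kalai}, let $0\le q\le d/2$, and let $F$ be a $d$-subset of $V$. Then $\ord_{[F]}D_q(\Delta)$ is odd if and only if $F$ is a facet of $\Delta$. In particular, each $D_q(\Delta)$ determines $\Delta$.
\end{theorem}

We follow the strategy of \cite{LNS}, which is to prove the Lefschetz property for parameters with $[F]=0$.

\begin{lemma}\label{lem:special}
Let $\Delta$ be as in Corollary \ref{cor:Kalai}, and let $Z$ be a non-face with $d$ elements. The strong Lefschetz property continues to hold if we set $a_{1v}=0$ for all $v\in Z$.
\end{lemma}

\begin{proof}
Define $K$, $\OO$, and $\kappa$ using the remaining indeterminates. The proofs of Theorem \ref{thm:aniso} and Lemma \ref{lem:support} use two properties of the matrix $(a_{tv})$. The first is that the minors of facets are units, and this remains true since no facet equals $Z$. The second is \eqref{eq:KX}, which remains true whenever the first entry of $I$ is not in $Z$ \cite[Section 2]{LNS}.

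Take $B=\{v\}$ with $v\notin Z$. Every sequence $I$ that occurs in the proof then contains $v$, and we may put $v$ first. Thus Lemma \ref{lem:support} holds for all $v\notin Z$. The columns indexed by $Z$ have rank $d-1$, so Lemma \ref{lem:corank} with $T=Z$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
Put $e=d-2q$. Suppose first that $F$ is not a face. Choose monomials $y_1,\dots,y_p$ that form a basis of the degree $q$ part of the Gorenstein quotient in Lemma \ref{lem:special}, with $Z=F$.

By the proof of Lemma \ref{lem:straighten}, the determinant $P=\det\big(\Vol(\ell^ey_jy_k)\big)$ is a polynomial divided by a product of minors of facets. It specializes to the corresponding determinant for the special parameters. The specialization sends $[F]$ to zero, but by Lemma \ref{lem:special} it does not send $P$ to zero. Hence $\ord_{[F]}P=0$. By Theorem \ref{thm:NS}, $\dim\Abar^q=p$, so $P$ represents $D_q(\Delta)$.

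Now let $F$ be a facet, and let $\Delta'$ be the stellar subdivision of $\Delta$ at $F$, with new vertex $w$. Then $F$ is a non-face of $\Delta'$. We extend scalars to include the indeterminates of $w$, and mark the objects belonging to $\Delta'$ with a prime. Write the column of $w$ as $a_w=\sum_{v\in F}\lambda_va_v$. By Cramer's rule, $\ord_{[F]}\lambda_v=-1$ for all $v\in F$.

Define $\pi(x_v)=x_v+\lambda_vx_w$ for $v\in F$, and $\pi(x_v)=x_v$ for $v\in V\setminus F$. The vertex $w$ is adjacent only to $F$, and $\pi(\theta_t)=\theta'_t$. So $\pi$ induces a map of Artinian reductions. It preserves the degree map, as one sees on a facet other than $F$. Multiplying the relations $\theta_t'$ by $x_w$ shows that $x_w\pi(x_v)=0$ for all $v\in V$. Furthermore,
\[
\ell'=\pi(\ell)+\gamma x_w,\qquad\text{where }\gamma=c_{1w}-\sum_{v\in F}\lambda_vc_{1v}\text{ has }\ord_{[F]}\gamma=-1 .
\]
Using $x_wx_v=-\lambda_vx_w^2$ for $v\in F$ on a facet that contains $w$, we find
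\[
\Vol'(x_w^d)=\pm\Big([F]\prod_{v\in F}\lambda_v\Big)^{-1},\qquad\text{and so}\qquad\ord_{[F]}\Vol'(x_w^d)=d-1 .
\]

If $q\ge1$, then $h''_q(\Delta')=h''_q(\Delta)+1$. The Hodge--Riemann form of $\Delta'$ is therefore the orthogonal sum of that of $\Delta$ and the line spanned by $x_w^q$. On this line it takes the value $\gamma^e\Vol'(x_w^d)$, whose order is $d-1-e=2q-1$. Since $\ord_{[F]}D_q(\Delta')$ is even, $\ord_{[F]}D_q(\Delta)$ is odd.

If $q=0$, then $\Vol'(\ell'^{\,d})=\Vol(\ell^d)+\gamma^d\Vol'(x_w^d)$. The left-hand side has order $0$ by the first part of the proof, and the last term has order $-1$. Hence $\Vol(\ell^d)$ has order $-1$.
\end{proof}

\section{Sharpness}

We now show that for $d=7$ the bound $d+1$ in Theorem \ref{thm:SLP}(1) cannot be raised, and the exception $d-2i=1$ in Theorem \ref{thm:SLP}(2) cannot be dropped.

Let $\Gamma$ be the complete $3$-skeleton on nine vertices. The existence of a rational homology $6$-sphere containing $\Gamma$ is due to Adiprasito and Hakavuori \cite[Appendix B]{AH}, and so is the idea of a half-integral correction to the intersection form. We include a construction because we need to know the singular set.

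\begin{proposition}\label{prop:sharp}
There is a $6$-dimensional rational homology sphere with exactly nine singular vertices and no singular edges for which $\cdot\,\ell:\Abar^3\to\Abar^4$ is not an isomorphism.
\end{proposition}

\begin{proof}
It suffices to find a rational homology $6$-sphere $\Delta\supseteq\Gamma$ with no singular edges, all of whose singular vertices lie in $\Gamma$. Indeed, $\Abar=A_K$ then surjects onto $K[\Gamma]/(\theta_1,\dots,\theta_7)$. Up to degree four, the latter is a polynomial ring in two variables, so its components of degrees three and four have dimensions $4$ and $5$. Thus $\cdot\,\ell$ is not onto, and by Theorem \ref{thm:SLP}(1) all nine vertices are singular.

We first explain how $\Gamma$ is kept as a subcomplex. After two derived subdivisions modulo $\Gamma$, the complex $\Gamma$ is induced, and the subcomplex $C$ on the remaining vertices is the closed complement of a regular neighborhood of $\Gamma$ \cite[Chapter 3]{RS}. The same holds in the link of each vertex of $\Gamma$. Every face is the join of a face of $\Gamma$ and a face of $C$, so any subdivision of $C$ extends without subdividing $\Gamma$. All surgeries below are performed inside $C$, or inside $C\cap\lk v$ for a vertex $v$ of $\Gamma$.

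\emph{Step 1: a manifold containing $\Gamma$.} Map $\Gamma$ to $S^6$ in general position. Replace a small ball around each double point by a punctured $S^3\times S^3$, in which the two sheets can be separated. This embeds $\Gamma$ in a connected sum $M$ of copies of $S^3\times S^3$. By \cite{AP}, $M$ has a PL triangulation with $\Gamma$ as a subcomplex.

For $3$-faces $\sigma,\tau$ of $\Gamma$, let $b(\sigma,\tau)$ be the intersection number of $\sigma$ with the image of $\tau$ under a small generic perturbation of $\Gamma$. It vanishes if $\sigma\cap\tau=\emptyset$. The intersection form of $M$ is skew-symmetric, so for $3$-cycles $z,z'$ of $\Gamma$,
\[
z\cdot z'=\sum_{\sigma,\tau}b(\sigma,\tau)z_\sigma z'_\tau=\tfrac12\sum_{\sigma,\tau}b(\sigma,\tau)\,(z_\sigma z'_\tau-z_\tau z'_\sigma).
\]
Thus the form is a finite sum of terms $\pm\frac12(z_\sigma z'_\tau-z_\tau z'_\sigma)$ with $\sigma\ne\tau$ and $\sigma\cap\tau\neq\emptyset$. Assign each term to a vertex of $\sigma\cap\tau$.

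\emph{Step 2: cancelling the form.} Let $v$ be a vertex of $\Gamma$, and let $L$ be the $5$-sphere $\lk v$. For each term assigned to $v$, take small meridian $2$-spheres $S$ and $S'$ of the triangles $\sigma\setminus v$ and $\tau\setminus v$. Pipe $S'$ to two meridians of $S$, so that $\Lk(S,S')=2\epsilon$ with a sign $\epsilon$ of our choice. Spheres belonging to different terms remain unlinked. Each sphere is unknotted, and so has a neighborhood $R\cong S^2\times D^3$.

We do surgery on all these spheres as follows. Let $R'\cong D^3\times S^2$ be triangulated so that it meets the given complex exactly in $\partial R'=\partial R$. Replace $v*R$ by $(v*R')\cup\big(w*(R\cup R')\big)$, where $w$ is a new vertex. This changes the link of $v$ to the surgered manifold $L'$ and creates no singular face other than $v$. The linking matrix $\Lambda$ of the spheres is block diagonal with blocks $\epsilon\left(\begin{smallmatrix}0&2\\-2&0\end{smallmatrix}\right)$. It is invertible over $\Q$, so $L'$ is a rational homology sphere.

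Let $y,y'$ be disjoint $2$-cycles in the complement of the spheres $S_1,S_2,\dots$ There are unique rational numbers $r_k$ such that $y-\sum_kr_kS_k$ has linking number zero with every sphere. Here each $S_k$ is pushed off to the boundary of its neighborhood. This cycle bounds rationally in the complement of the spheres, while each $S_k$ bounds a disk in the part added by surgery. Hence
\[
\Lk_{L'}(y,y')=\Lk_L(y,y')-\sum_kr_k\Lk_L(S_k,y').
\]
If $y$ is the link of $v$ in $z$, and $y'$ is a small push-off of the link of $v$ in $z'$, then each pair $S,S'$ contributes $\pm\frac{\epsilon}{2}(z_\sigma z'_\tau-z_\tau z'_\sigma)$ to this correction.

Now perturb $z'$ so that it is a cone near each of the nine vertices and is transverse to $z$ elsewhere. Then $z\cdot z'$ is the signed number of crossings plus the linking numbers at these vertices, and the surgeries at $v$ change only the term at $v$. So we can choose the signs $\epsilon$ to cancel every term found in Step 1.

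The result is an oriented rational homology manifold $Y\supseteq\Gamma$ in which all $3$-cycles of $\Gamma$ have pairwise intersection number zero. Topologically, $Y$ arises from $M$ by removing nine balls, attaching $3$-handles, and coning off rational homology spheres. Hence $H_1(Y;\Q)=H_2(Y;\Q)=0$. Since $\Gamma$ has codimension three, $M\setminus\Gamma$ is simply connected, and therefore so is $Y\setminus\Gamma$.

\emph{Step 3: killing the middle homology.} Suppose that $H_3(Y;\Q)\ne0$. The image of $H_3(\Gamma;\Q)$ is isotropic, so some non-zero class $\xi$ is orthogonal to it. By duality, $\xi$ comes from $H_3(Y\setminus\Gamma;\Q)$.

The space $Y\setminus\Gamma$ is a simply connected PL $6$-manifold, and hence smoothable. By the Hurewicz theorem and Whitney's embedding theorem, a non-zero multiple of $\xi$ is represented in it by an embedded $3$-sphere. The normal bundle is trivial because $\pi_2(SO(3))=0$. As $\xi\ne0$ over $\Q$, surgery on this sphere lowers $\beta_3$ by two and keeps $\beta_1=\beta_2=0$. It does not change a neighborhood of $\Gamma$, and the complement of $\Gamma$ stays simply connected. After finitely many such surgeries $\beta_3=0$, and by Poincar\'e duality we have reached the required rational homology sphere.
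\end{proof}

We end with two questions. By Theorem \ref{thm:aniso}(1), a product of $d-2i$ \emph{independent} generic linear forms gives an isomorphism $\Abar^i\to\Abar^{d-i}$ as soon as $d-2i\ge s$. For powers of a single form, Theorem \ref{thm:SLP}(2) reaches this range only when $s\le2$.

\begin{problem}
Suppose that every singular face of an oriented pseudomanifold has fewer than $s$ vertices. Is $\cdot\,\ell^{d-2i}$ an isomorphism whenever $d-2i\ge s$?
\end{problem}

The sphere of Proposition \ref{prop:sharp} has no Lefschetz element, but by Theorem \ref{thm:g} its $g$-vector is an $M$-vector. A counterexample to the numerical statement would need a singular set that is not sparse.

\begin{problem}
Is the $g$-vector of every rational homology sphere an $M$-vector?
\end{problem}

\end{document}
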